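\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GF}[1]{\mathbb{F}_{#1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Hom}{Hom}
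\DeclareMathOperator{\res}{res}

\begin{document}

\title{On higher property (T) for universal lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a ring $R$ of stable rank at most $s$, we bound the spectrum of the orthogonality graph of $R^n$ in every unitary representation of the elementary group $\EL_n(R)$.
We then apply Garland's method to the frame complex of $R^n$.
If $R$ is finitely generated and $n\geq 4k+s+7$, we deduce that $H^k(\EL_n(R),V)=0$ for all unitary representations $V$ without invariant vectors.
In particular, the universal lattice $\SL_n(\ZZ[x_1,\ldots,x_d])$ has the higher Kazhdan property $(T_k)$ when $n\geq 4k+d+9$.
We also prove the analogous vanishing in bounded cohomology, where finite generation is not needed.
\end{abstract}

\subjclass[2020]{20J06, 22D55, 05E45, 19B14}

\keywords{Higher property (T), universal lattice, frame complex, Garland's method, bounded cohomology}

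\maketitle

\section{Introduction}

In \cite{PW} and \cite{Pit}, Piterman--Welker and Piterman studied the frame complexes of finite unitary and symplectic spaces.
These are the clique complexes of suitable orthogonality graphs, and their links are frame complexes of smaller spaces.
Hence the eigenvalues of one family of graphs supply all the input for Garland's method \cite{Garland}.
Moreover, the non-trivial normalised eigenvalues decay exponentially with the dimension.
For this reason, the method gives vanishing of homology in a linear range of degrees even over the field with two elements.

In this article, we carry this idea over to infinite rings and use it to study higher property (T).
Following Bader and Sauer \cite{BS1}, a group $G$ has \emph{property $(T_k)$} if $H^j(G,V)=0$ for all $1\leq j\leq k$ and all unitary representations $V$ with $V^G=0$.
It has \emph{property $[T_k]$} if this holds without the condition $V^G=0$.
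For countable groups and $k=1$, both notions are Kazhdan's property (T).

The groups $\SL_n(\ZZ[x_1,\ldots,x_d])$ were named \emph{universal lattices} by Shalom \cite{Sh99}.
They map onto the elementary group $\EL_n(R)$ of every commutative ring $R$ with $d$ generators.
Shalom \cite{Sh06} and Vaserstein \cite{V06} proved that they have property (T) for $n\geq 3$, and Ershov and Jaikin-Zapirain \cite{EJ} extended this to $\EL_n(R)$ for all finitely generated rings.
On the other hand, $\SL_n(\ZZ)$ has property $(T_{n-2})$ by \cite[Theorem A]{BS1}.
This leads to the problem of whether universal lattices of large rank have higher property (T).

The proof in \cite{BS1} passes through the ambient Lie group, and there is no such group when $d\geq 1$.
Indeed, the survey \cite{BS2} points out that essentially all the examples known at the time were lattices in semisimple groups.
It also leaves open the non-uniform lattices in positive characteristic, such as $\SL_n(\GF{q}[x])$.
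Marchionna \cite{Mar} has since treated groups acting on twin buildings of large thickness, and her results cover $\SL_n(\GF{q}[x])$ if $q$ is large compared with $n^2$.
To our knowledge, $\SL_n(\ZZ[x])$ was not known to have property $(T_2)$ for any $n\geq 3$.

The picture for bounded cohomology $H^*_b$ is similar.
Monod \cite{Mon10} proved vanishing theorems in higher degrees for lattices in semisimple groups.
For universal lattices with $n\geq 4$, Mimura \cite{Mim} showed that the comparison map $H^2_b\to H^2$ is injective for unitary and $L^p$ coefficients without invariant vectors.

Our main result solves the problem in every degree, and for all rings of finite Bass stable rank $\sr(R)$.
This class contains every finitely generated commutative ring.

\begin{theorem}
\label{main:thm}
Let $R$ be a ring with $\sr(R)\leq s$, and let $V$ be a unitary representation of $\EL_n(R)$ without non-zero invariant vectors.
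\begin{enumerate}
    \item If $R$ is finitely generated and $n\geq 4k+s+7$, then $H^k(\EL_n(R),V)=0$.
    Thus $\EL_n(R)$ has property $(T_k)$.
    \item If $n\geq 2k+s+11$, then $H^k_b(\EL_n(R),V)=0$.
\end{enumerate}
\end{theorem}

This determines the whole unitary cohomology of universal lattices in a linear range.
Let $\Lambda^*$ be the exterior algebra over $\CC$ with one generator in each of the degrees $5,9,13,\ldots$

\begin{corollary}
\label{main:coro}
Let $d\geq 0$.
\begin{enumerate}
    \item Let $n\geq 4k+d+9$ and let $\Gamma$ have finite index in $\SL_n(\ZZ[x_1,\ldots,x_d])$.
    Then $H^k(\Gamma,V)\cong \Lambda^k\otimes V^\Gamma$ for every unitary representation $V$ of $\Gamma$.
    \item If $n\geq 4k+d+8$, then $\SL_n(\GF{q}[x_1,\ldots,x_d])$ has property $[T_k]$ for every prime power $q$.
\end{enumerate}
\end{corollary}

The input for Garland's method is the following estimate.
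The \emph{orthogonality graph} $\G(R^n)$ has as vertices the pairs $(x,\varphi)$, where $x\in R^n$ and $\varphi$ is a linear form with $\varphi(x)=1$.
Two vertices $(x,\varphi)$ and $(y,\psi)$ are adjacent if $\varphi(y)=\psi(x)=0$.
In a unitary representation, $P_H$ denotes the orthogonal projection onto the vectors fixed by a subgroup $H$.

\begin{theorem}
\label{main:eigenvalues}
Let $\sr(R)\leq s$, $n\geq s+3$ and $G=\EL_n(R)$.
If $a,b$ are adjacent vertices of $\G(R^n)$, with stabilisers $G_a,G_b$, then in every unitary representation of $G$ we have
\[ \|P_{G_a}P_{G_b}-P_G\|\leq \lambda_n:=2^{5-n/2}.\]
\end{theorem}

For finite $R$, this says that the non-trivial normalised eigenvalues of $\G(R^n)$ have absolute value at most $\lambda_n$ (see Remark \ref{rk:finite}).

In contrast with the classical setting of Garland's method, the stabilisers here are infinite.
So the method does not give vanishing directly.
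It shows instead that restriction from $\EL_n(R)$ to $\EL_{n-1}(R)$ is injective in cohomology.
To see that this restriction is also zero, we prove a higher-degree version of relative property (T) for the affine group $R^m\rtimes\EL_m(R)$ (Theorem \ref{thm:affine}).

The paper is arranged as follows.
Section 2 collects the facts that we need on elementary groups and frames, and Section 3 contains the proof of Theorem \ref{main:eigenvalues}.
Section 4 deals with connectivity, and Section 5 with the affine group.
We run Garland's method in Section 6, where we obtain Theorem \ref{main:thm} and Corollary \ref{main:coro}.
Section 7 comments on the ranges and on what remains open.

\section{Elementary groups and frames}

Rings are associative with $1\neq 0$.
We regard $R^n$ as a right module of columns, with standard basis $e_1,\ldots,e_n$ and dual basis $e_1^*,\ldots,e_n^*$.
A sequence of vectors is \emph{unimodular} if the matrix with these columns has a left inverse.
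The group $\EL_n(R)$ is generated by the elementary matrices $e_{ij}(r)$, where $i\neq j$ and $r\in R$.

From now on, $R$ is a ring with $\sr(R)\leq s$, where $s\geq 1$, and we write $G_n=\EL_n(R)$.
We embed $G_{n-p}$ in $G_n$ by letting it act on the last $n-p$ coordinates.
The following facts are due to Bass and Vaserstein \cite{Bass,V69,V71}.
Item (1) with $n=s+1$ is the definition of $\sr(R)\leq s$.

\begin{lemma}
\label{lm:stableRank}
The following assertions hold.
\begin{enumerate}
    \item If $n\geq s+1$ and $x\in R^n$ is unimodular, then there are $t_j\in R$ such that $(x_j+t_jx_1)_{2\leq j\leq n}$ is unimodular.
    \item If $n\geq s+2$, then $\GL_n(R)\cap G_{n+1}=G_n$.
    \item $\sr(R^{\mathrm{op}})\leq s$ and $\sr(M_2(R))\leq \lfloor s/2\rfloor+1$.
    \item A commutative noetherian ring of Krull dimension $d$ has stable rank at most $d+1$.
\end{enumerate}
\end{lemma}

We also use three results on classical property (T).
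Item (1) is proved in \cite{Kas}, extending the commutative case in \cite{Sh99}.
For items (2) and (3), see \cite{EJ} and \cite[Theorem 1.2]{EJK}.

\begin{theorem}
\label{thm:knownT}
Let $S$ be any ring and let $n\geq 3$.
\begin{enumerate}
    \item If $S$ is finitely generated, a unitary representation of $S^2\rtimes \EL_2(S)$ with almost invariant vectors has a non-zero $S^2$-invariant vector.
    \item There is $\kappa>0$ with the following property.
    If a unitary representation of $\EL_n(S)$ has a unit vector that every elementary matrix moves by less than $\kappa$, then it has a non-zero invariant vector.
    \item If $S$ is finitely generated, then $\EL_n(S)$ has property (T).
\end{enumerate}
\end{theorem}

A \emph{$p$-frame} of $R^n$ is an ordered $p$-tuple of pairwise adjacent vertices of $\G(R^n)$.
Let $\F_p$ be the set of $p$-frames, so that $\F_0$ is a point.
For $\sigma\in\F_p$ and $1\leq i\leq p$, we write $\sigma_i$ for the frame obtained by deleting the $i$-th vertex.
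With these faces, the non-empty frames form a semi-simplicial set, the \emph{frame complex} $\F(R^n)$.
Its augmented chain complex is $\ZZ[\F_*]$, with $\partial\sigma=\sum_i(-1)^{i-1}\sigma_i$.
The group $G_n$ acts on frames through $g(x,\varphi)=(gx,\varphi g^{-1})$.
The \emph{standard $p$-frame} is $\varepsilon_p=((e_1,e_1^*),\ldots,(e_p,e_p^*))$.

Consider the subgroups of $G_n$ given by the first column and the first row:
\[ C=\gen{e_{j1}(r) : j\geq 2,\ r\in R},\qquad L=\gen{e_{1j}(r) : j\geq 2,\ r\in R}.\]
Both are isomorphic to the additive group $R^{n-1}$ and are normalised by $G_{n-1}$.

\begin{lemma}
\label{lm:transitive}
The following assertions hold.
\begin{enumerate}
    \item If $n\geq s+1$, every unimodular vector of $R^n$ lies in $CLCe_1$.
    \item If $n\geq s+3$, then $G_n=CLCLG_{n-1}$.
    \item If $n-p\geq s+2$, then $G_n$ is transitive on $\F_p$, and the stabiliser of $\varepsilon_p$ is $G_{n-p}$.
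\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ be unimodular.
By Lemma \ref{lm:stableRank}(1), an element of $C$ makes its last $n-1$ coordinates unimodular.
Then an element of $L$ makes the first coordinate equal to $1$, and an element of $C$ clears the others.
This gives (1).
By Lemma \ref{lm:stableRank}(2), the stabiliser of $e_1$ is $LG_{n-1}$, so (2) follows.
Finally, $L$ is simply transitive on the forms $\varphi$ with $\varphi(e_1)=1$, which gives (3) for $p=1$.
The neighbours of $(e_1,e_1^*)$ span a copy of $\G(R^{n-1})$, so the general case follows by induction.
\end{proof}

\section{Angles and eigenvalues}

In this section we prove Theorem \ref{main:eigenvalues}.
Let $n\geq s+3$ and let $V$ be a unitary representation of $G=G_n$.
After passing to $(V^G)^\perp$, we may assume that $V^G=0$.
By Lemma \ref{lm:transitive}(3), we may take $a=(e_1,e_1^*)$, so $G_a=G_{n-1}$.
Transitivity on vertices only used item (1) of that lemma, so $G_a$ is transitive on the neighbours of $a$, and we may take $b=(e_2,e_2^*)$.
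Note that $P_C$ and $P_L$ preserve $V^{G_a}$.

For $N\in\{C,L\}$, let $N'\leq N$ be the subgroup generated by the elementary matrices of $N$ with $j\geq 3$.
Then $N'\leq G_b$.

\begin{lemma}
\label{lm:hyperplanes}
If $v\in V^{G_a}$ and $N\in\{C,L\}$, then
\[ \|P_{N'}v-P_Nv\|^2\leq \frac{\|v\|^2}{2^{n-1}-1}.\]
\end{lemma}

\begin{proof}
Identify $N$ with $R^{n-1}$.
For each non-zero $c\in\{0,1\}^{n-1}$, let
\[ N_c=\Big\{x\in R^{n-1} : \sum_j c_jx_j=0\Big\}.\]
The group $\EL_{n-1}(\ZZ)$ is transitive on primitive integer vectors.
Hence $N_c$ is conjugate to $N'$ under $G_a$, and therefore $\|(P_{N_c}-P_N)v\|=\|(P_{N'}-P_N)v\|$.

Let $c\neq c'$.
Without loss of generality, $(c_i,c_i')=(1,0)$ for some $i$.
Also $c'_j=1$ for some $j$, so the matrix with rows $c,c'$ has a $2\times 2$ minor equal to $\pm1$.
Thus $(c,c'):R^{n-1}\to R^2$ is onto, which implies that $N_c+N_{c'}=N$.
Since $N$ is abelian, we get $P_{N_c}P_{N_{c'}}=P_N$.
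So the $2^{n-1}-1$ projections $P_{N_c}-P_N$ are pairwise orthogonal, and the lemma follows from Bessel's inequality.
\end{proof}

The next lemma uses the stable range in the same way as \cite{Sh06}.

\begin{lemma}
\label{lm:gap}
The restrictions of $P_CP_L$ and $P_LP_C$ to $V^{G_a}$ have norm at most $\rho:=\sqrt{7/8}$.
\end{lemma}

\begin{proof}
Let $v$ be a unit vector fixed by $L$ and $G_a$, and put $t=\|v-P_Cv\|$.
Every element of $C$ moves $v$ by at most $2t$.
By Lemma \ref{lm:transitive}(2), $\|gv-v\|\leq 4t$ for all $g\in G$.
On the other hand, the closed convex hull of $Gv$ contains $P_Gv=0$.
Hence $\inf_g\operatorname{Re}\gen{gv,v}\leq 0$, that is, $\sup_g\|gv-v\|^2\geq 2$.
We conclude that $t^2\geq 1/8$ and $\|P_Cv\|^2\leq 7/8$.
This bounds the first operator, and the second one is its adjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:eigenvalues}]
Let $v\in V^{G_a}$ and $w\in V^{G_b}$ be unit vectors.
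Define $v_0=v$ and $v_{j+1}=P_{N_j}v_j$, where $N_j=C$ for even $j$ and $N_j=L$ for odd $j$.
All these vectors lie in $V^{G_a}$, and $\|v_j\|\leq\rho^{j-1}$ for $j\geq 1$ by Lemma \ref{lm:gap}.
Since $N_j'$ fixes $w$, Lemma \ref{lm:hyperplanes} gives
\[ |\gen{v_j-v_{j+1},w}|=|\gen{P_{N_j'}v_j-P_{N_j}v_j,w}|\leq \frac{\|v_j\|}{\sqrt{2^{n-1}-1}}.\]
Summing over $j\geq 0$, we obtain
\[ |\gen{v,w}|\leq \frac{1+(1-\rho)^{-1}}{\sqrt{2^{n-1}-1}}\leq\frac{17}{\sqrt{2^{n-1}-1}}\leq 2^{5-n/2}.\qedhere\]
\end{proof}

\begin{remark}
\label{rk:finite}
Suppose that $R$ is finite and write $b=ga$.
The functions on the vertices of $\G(R^n)$ are the $G_a$-fixed vectors of the right regular representation.
On them, the normalised adjacency matrix acts as $P_{G_a}gP_{G_a}=P_{G_a}P_{G_b}g$.
Hence its eigenvalues on the functions of mean zero lie in $[-\lambda_n,\lambda_n]$.

The exponent in Theorem \ref{main:eigenvalues} cannot be improved.
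Take $R=\GF{2}$, $M=2^n-1$ and $V=\ell^2(\GF{2}^n\setminus\{0\})$.
The functions $v=\delta_{e_1}-1/M$ and $w(x)=(-1)^{x_2}+1/M$ have mean zero and are fixed by $G_a$ and $G_b$ respectively.
They satisfy $\gen{v,w}>1$, $\|v\|<1$ and $\|w\|<2^{n/2}$.
\end{remark}

\section{Connectivity}

A complex or poset is \emph{$c$-acyclic} if its reduced integral homology vanishes in degrees $\leq c$.
We start from two known results.
Item (1) below is \cite[Theorem 2.6]{vdK}, in the form recalled in \cite[Theorem 1.1]{MvdK}.
Item (2) follows from \cite[Theorem 3.5]{Cha}; see also \cite[Section 5.3]{RWW}.

\begin{theorem}[van der Kallen, Charney]
\label{thm:knownConn}
Let $S$ be a ring with $\sr(S)\leq t$.
\begin{enumerate}
    \item Let $v$ be a unimodular sequence in $S^{u+1}$, possibly empty.
    The poset of non-empty sequences $w$ of vectors of $S^{u-1}+e_u$ such that $(w,v)$ is unimodular, ordered by taking subsequences, is $(u-t-2-|v|)$-connected.
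    \item $\F(S^n)$ is $\lfloor (n-t-3)/2\rfloor$-connected.
\end{enumerate}
\end{theorem}

For bounded cohomology we need a uniform version of item (2).
Results of this kind are due to Kastenholz and Sroka \cite{KS}, and we include a short proof of the one we use.

\begin{lemma}
\label{lm:contraction}
For $0\leq p\leq (n-s-1)/2$ there are linear maps $\eta:\ZZ[\F_p]\to\ZZ[\F_{p+1}]$ such that $\partial\eta+\eta\partial=\Id$ and $\sup_{\sigma\in\F_p}\|\eta\sigma\|_1<\infty$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:knownConn}(2), every cycle of $\ZZ[\F_p]$ is a boundary in this range.
We claim that cycles of bounded $\ell^1$-norm have fillings of bounded $\ell^1$-norm.
Otherwise, take cycles $z_i$ of bounded norm whose least fillings have norms tending to infinity.
Let $S$ be a non-principal ultrapower of $R$.
By \L o\'s's theorem, $\sr(S)\leq s$ and $\F(S^n)$ is the ultrapower of $\F(R^n)$.
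Each $z_i$ is a signed sum of boundedly many frames, so the $z_i$ define a cycle of $\F(S^n)$.
This cycle bounds a finite chain by Theorem \ref{thm:knownConn}(2).
Representatives of that chain are fillings of bounded norm of infinitely many $z_i$, a contradiction.

Now define $\eta$ by induction on $p$, letting $\eta\sigma$ be a least filling of the cycle $\sigma-\eta\partial\sigma$.
\end{proof}

Next we introduce the complexes that we will use for the affine group.

\begin{definition}
A \emph{block} of $R^m$ is a direct summand isomorphic to $R^2$.
For a submodule $U\leq R^m$, let $\B_U$ be the simplicial complex whose vertices are the blocks not contained in $U$.
A finite set of blocks is a simplex if their sum is direct and is a direct summand of $R^m$.
We write $\B_U^{>k}$ for the poset of simplices with more than $k$ vertices.
\end{definition}

\begin{proposition}
\label{prop:blocks}
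If $m\geq 4k+s+4$ and $U\neq R^m$, then $\B_U^{>k}$ is $(k-1)$-acyclic.
\end{proposition}

\begin{proof}
Put $S=M_2(R)$, $t=\lfloor s/2\rfloor+1$, $u=\lfloor m/2\rfloor$ and $c=u-t-2$.
Then $\sr(S)\leq t$ and $c\geq 2k-1$.

Choose a maximal submodule $U'\supseteq U$.
The simple module $R^m/U'$ is generated by the image of some basis vector, say $e_1$.
After replacing each $e_j$, $j\geq 2$, by a suitable $e_j-e_1r_j$, we may assume that $e_2,\ldots,e_m\in U'$.
Then no vector with first coordinate $1$ lies in $U$.

\medskip

\textbf{Claim.} For every simplex $\sigma$ of $\B_U$, including $\sigma=\emptyset$, the link of $\sigma$ is $(c-|\sigma|)$-acyclic.

\medskip

By adding zero rows, regard $m\times 2$ matrices over $R$ as vectors of $S^{u+1}$.
Let $X$ be the simplicial complex of unimodular sets of such vectors, each of which has image not contained in $U$.
Taking images is a simplicial map $X\to\B_U$, and choosing a basis in each block gives a section.
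So each link of $\B_U$ is a retract of a link of $X$, and it is enough to prove the claim for $X$.

Let $A$ be the set of vectors of $S^u$ with first coordinate $1\in S$.
By our choice of basis, all of them are vertices of $X$.
For a simplex $\sigma$ of $X$, let $A_\sigma$ be the subcomplex of $\Lk_X(\sigma)$ spanned by its vertices in $A$.
A total order on $A$ exhibits the face poset of $A_\sigma$ as a retract of a poset as in Theorem \ref{thm:knownConn}(1).
Hence $A_\sigma$ is $(c-|\sigma|)$-acyclic.

Now $\Lk_X(\sigma)$ is obtained from $A_\sigma$ by attaching the contractible complexes $\tau*A_{\sigma\cup\tau}$ along $\partial\tau*A_{\sigma\cup\tau}$.
Here $\tau$ runs, in order of increasing size, through the non-empty simplices of the link with no vertex in $A$.
The complex $\partial\tau*A_{\sigma\cup\tau}$ is a $(|\tau|-1)$-fold suspension of $A_{\sigma\cup\tau}$, so it is $(c-|\sigma|-1)$-acyclic.
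Thus each attachment preserves $(c-|\sigma|)$-acyclicity, and the claim holds.

\medskip

We recover the face poset of $\B_U$ from $\B_U^{>k}$ by adding the simplices of sizes $k,k-1,\ldots,1$, in this order.
Adding $\sigma$ cones off the face poset of its link, which is $(c-k)$-acyclic by the claim.
Therefore $\widetilde{H}_i(\B_U^{>k})$ embeds in $\widetilde{H}_i(\B_U)=0$ for $i\leq c-k$.
Since $c-k\geq k-1$, we are done.
\end{proof}

\section{The affine group}

In this section, we extend Theorem \ref{thm:knownT}(1) to higher degrees.
We will resolve a representation of the affine group by modules to which the following standard lemma applies.

\begin{lemma}
\label{lm:product}
Let $V$ be a unitary representation of $H=H_1\times\cdots\times H_l$ in which no factor $H_i$ has almost invariant vectors.
Then $H^j(H,V)=0$ for $j<l$.
\end{lemma}

\begin{proof}
We use induction on $l$, the case $l=0$ being empty.
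Let $K=H_2\times\cdots\times H_l$.
By induction and the Hochschild--Serre spectral sequence, $H^j(H,V)=0$ for $j<l-1$ and $H^{l-1}(H,V)=H^{l-1}(K,V)^{H_1}$.
By hypothesis, there is a finite set $F\subseteq H_1$ such that $\Delta=\sum_{g\in F}(1-g^{-1})(1-g)$ is invertible on $V$.
Since $\Delta$ commutes with $K$, it acts invertibly on $H^{l-1}(K,V)$.
It also kills the $H_1$-invariant classes, so these are zero.
\end{proof}

\begin{theorem}
\label{thm:affine}
Let $R$ be finitely generated, $m\geq 4k+s+4$ and $Q=R^m\rtimes\EL_m(R)$.
If $V$ is a unitary representation of $Q$ without non-zero $R^m$-invariant vectors, then $H^j(Q,V)=0$ for all $j\leq k$.
\end{theorem}

\begin{proof}
We view $Q$ as a group of affine transformations of $R^m$, acting on submodules through linear parts.
Each submodule $B$ is a group of translations.
The projections $P_B$ commute with each other, and $qP_Bq^{-1}=P_{qB}$ for $q\in Q$.

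For a chain $\tau=(\tau^0\subsetneq\cdots\subsetneq\tau^p)$ in the poset $\B_0^{>k}$, define the projection
\[ E_\tau=\prod_{B\in\tau^p}(\Id-P_B).\]
If $\tau'$ is a subchain of $\tau$, then $E_\tau\leq E_{\tau'}$.
Let $D^p=\prod_\tau E_\tau V$, where the product runs over the chains with $p+1$ terms.
This is a $Q$-module via $(qf)(\tau)=qf(q^{-1}\tau)$.
The maps $v\mapsto(E_\tau v)_\tau$ and $(\delta f)(\tau)=\sum_i(-1)^iE_\tau f(\partial_i\tau)$ give a complex of $Q$-modules
\begin{equation}
\label{eq:resolution}
0\to V\to D^0\to\cdots\to D^{k-1}\to D^k.
\end{equation}

\medskip

\textbf{Claim 1.} The sequence (\ref{eq:resolution}) is exact.

\medskip

Let $\A$ be the unital $\CC$-algebra generated by the projections $P_{xR}$, $x\in R^m$; we take no closure.
It contains every $E_\tau$, since $P_{xR+yR}=P_{xR}P_{yR}$.
Put $K_{-1}=\A$ and $K_p=\bigoplus_\tau\A E_\tau$.
The alternating sums of the inclusions $\A E_\tau\subseteq\A E_{\partial_i\tau}$ make $K_*$ a complex of projective $\A$-modules.
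The sequence (\ref{eq:resolution}) is the beginning of $\Hom_\A(K_*,V)$.
So it suffices to show that $K_*$ is exact in degrees $\leq k-1$, because it then has a contracting homotopy in these degrees.

We check exactness locally.
The algebra $\A$ is commutative and is a directed union of finite products of copies of $\CC$.
Hence its localisation at a maximal ideal is a character $\theta:\A\to\CC$.
Let
\[ U=\{x\in R^m : \theta(P_{xR})=1\}.\]
This is a submodule, since $P_{xR}P_{yR}\leq P_{zR}$ for $z\in xR+yR$.
It is proper, since $P_{e_1R}\cdots P_{e_mR}=P_{R^m}=0$.
For a block $B$, we have $\theta(P_B)=1$ if and only if $B\leq U$.
Thus $\A E_\tau$ localises to $\CC$ if $\tau$ is a chain of $\B_U^{>k}$, and to $0$ otherwise.
So $K_*$ localises to the augmented chain complex of $\B_U^{>k}$ over $\CC$, and Claim 1 follows from Proposition \ref{prop:blocks}.

\medskip

\textbf{Claim 2.} $H^j(Q,D^p)=0$ for all $j\leq k$ and all $p$.

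\medskip

The module $D^p$ is a product of modules coinduced from the stabilisers $Q_\tau$.
By Shapiro's lemma, we must show that $H^j(Q_\tau,E_\tau V)=0$ for $j\leq k$.
Write $\tau^p=\{B_1,\ldots,B_l\}$, where $l>k$.
Let $H_i$ be the group of those $q\in Q$ such that $q(y)-y\in B_i$ for all $y\in R^m$, and whose linear part fixes $B_{i'}$ pointwise for all $i'\neq i$.
Then $H_i\leq Q_\tau$, and conjugation by $Q_\tau$ permutes these subgroups.
Given $q_i\in H_i$, write $q_i(y)=y+f_i(y)$.
The product of the $q_i$ in any order is $y\mapsto y+\sum_if_i(y)$.
Hence the $H_i$ generate their direct product $H$, which is normal in $Q_\tau$.

Choose a basis of $B_i$ and a complement to $B_i$ containing the other $B_{i'}$.
Let $\EL_2(R)$ act on $B_i$, and trivially on the complement.
Its generators have the form $\Id+x\psi$, with $x$ unimodular and $\psi$ a linear form vanishing on $x$.
They lie in $\EL_m(R)$, since Lemma \ref{lm:transitive}(1) reduces this to the case $x=e_1$.
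So $H_i$ contains $B_i\rtimes\EL_2(R)$.
Since $E_\tau V$ has no non-zero $B_i$-invariant vectors, it has no almost $H_i$-invariant vectors by Theorem \ref{thm:knownT}(1).
Lemma \ref{lm:product} now gives $H^j(H,E_\tau V)=0$ for $j\leq k$, and Claim 2 follows from the Hochschild--Serre spectral sequence.

\medskip

Finally, let $Z^0=V$ and let $Z^p$ be the image of $D^{p-1}$ in $D^p$.
By Claim 1, we have exact sequences $0\to Z^p\to D^p\to Z^{p+1}\to 0$ for $p<k$.
By Claim 2, for $j\leq k$ we get
\[ H^j(Q,V)\cong H^{j-1}(Q,Z^1)\cong\cdots\cong H^0(Q,Z^j)\subseteq H^0(Q,D^j)=0.\qedhere\]
\end{proof}

\section{Garland's method on the frame complex}

Let $V$ be a unitary representation of $G=G_n$.
Write $V_p$ for the space of $G$-equivariant functions $\F_p\to V$, with differential
\[ (\delta f)(\sigma)=\sum_i(-1)^{i-1}f(\sigma_i).\]
If $n-p\geq s+2$, evaluation at $\varepsilon_p$ identifies $V_p$ with the Hilbert space $V^{G_{n-p}}$, and all the values of $f\in V_p$ have norm $\|f\|$.
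The next proposition is the form of Garland's theorem that we need; compare \cite{Garland,BSw}.

\begin{proposition}
\label{prop:garland}
Let $n\geq 2k+s+11$ and $1\leq r\leq k+1$.
There are bounded operators $h':V_r\to V_{r-1}$ and $h'':V_{r+1}\to V_r$ such that $\delta h'+h''\delta=\Id$.
\end{proposition}

\begin{proof}
Let $P_\sigma$ be the projection onto the vectors fixed by the stabiliser $G_\sigma$ of a frame $\sigma$.
For $p\leq k+1$, define $h:V_{p+1}\to V_p$ by
\[ (hf)(\sigma)=P_\sigma f(a,\sigma),\]
where $a$ is any vertex such that $(a,\sigma)$ is a frame.
This does not depend on $a$, since $G_\sigma$ is transitive on such vertices.
Clearly $\|h\|\leq 1$.
Let $\Theta_p=h\delta+\delta h$, acting on $V_p$.
From the definitions,
\[ (\Theta_pf)(\sigma)=f(\sigma)+\sum_{i=1}^p(-1)^i(P_\sigma-P_{\sigma_i})f(a,\sigma_i).\]

The link of $\sigma_i$ is a copy of $\F(R^{n-p+1})$, on which $G_{\sigma_i}$ acts as $G_{n-p+1}$.
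In this group, the stabiliser of $a$ fixes $f(a,\sigma_i)$, and $G_\sigma$ is the stabiliser of a vertex adjacent to $a$.
By Theorem \ref{main:eigenvalues}, each summand has norm at most $\lambda_{n-p+1}\|f\|$.
Since $n-k\geq k+12$, we get
\[ \|\Theta_p-\Id\|\leq (k+1)\lambda_{n-k}\leq (k+1)2^{-1-k/2}<1.\]
So $\Theta_p$ is invertible.
As $\Theta_r\delta=\delta\Theta_{r-1}$, we can take $h'=\Theta_{r-1}^{-1}h$ and $h''=\Theta_r^{-1}h$.
\end{proof}

We insert this into Quillen's spectral sequence for homological stability.
Both cohomology theories can be treated at once.
So let $\HH$ stand for either $H$ or $H_b$, and in the second case require all the functions below to be bounded.

Consider the double complex whose $(p,q)$-term consists of the equivariant functions $G^{q+1}\times\F_p\to V$, for $p,q\geq 0$.
Its $q$-th row is the complex of all functions $G^q\times\F_*\to V$.
By Lemma \ref{lm:contraction}, this row is exact at $p\leq (n-s-1)/2$.
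If $n-p\geq s+2$, the $p$-th column is the complex of $G_{n-p}$-equivariant functions $G^{*+1}\to V$, which computes $\HH^*(G_{n-p},V)$.
We obtain a spectral sequence with
\begin{equation}
\label{eq:spectral}
\begin{cases}
E_1^{p,q}=\HH^q(G_{n-p},V) & \text{if } n-p\geq s+2,\\
E_\infty^{p,q}=0 & \text{if } p+q\leq (n-s-1)/2.
\end{cases}
\end{equation}
The $i$-th face of $\varepsilon_{p+1}$ is $g_i\varepsilon_p$, where $g_i$ is a signed permutation matrix of determinant $1$ in the first $p+1$ coordinates.
Since $g_i$ centralises $G_{n-p-1}$, the first differential is
\begin{equation}
\label{eq:d1}
d_1=\sum_{i=1}^{p+1}(-1)^{i-1}(g_i)_*\circ\res:\HH^q(G_{n-p},V)\to\HH^q(G_{n-p-1},V),
\end{equation}
where $g_i$ acts on the coefficients.
For $q=0$, this is $\delta:V_p\to V_{p+1}$.

With trivial coefficients we recover the usual stability theorem, as in \cite{vdK} and \cite{KS}.

\begin{lemma}
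\label{lm:trivial}
If $G_n$ acts trivially on $V$ and $n\geq 2q+s+5$, then the restriction $\HH^q(G_n,V)\to\HH^q(G_{n-1},V)$ is bijective.
\end{lemma}

\begin{proof}
We use induction on $q$, the case $q=0$ being clear.
By (\ref{eq:d1}), $d_1$ is the restriction for even $p$ and is zero for odd $p$.
So we have to prove that $E_2^{0,q}=E_2^{1,q}=0$.
By (\ref{eq:spectral}), it is enough to see that the targets of their higher differentials vanish.
These are subquotients of $E_2^{p,q-r+1}$, with $2\leq r\leq q+1$ and $p\in\{r,r+1\}$.
Such a term is the kernel or the cokernel of the restriction from $G_{n-p'}$ to $G_{n-p'-1}$ in degree $q-r+1$, where $p'=2\lfloor p/2\rfloor\leq 2r-2$.
Since $n-p'\geq 2(q-r+1)+s+5$, it is zero by induction.
\end{proof}

Let us say that a group is \emph{$\HH^q$-rigid} if $\HH^q$ vanishes on all its unitary representations without non-zero invariant vectors.
Every group is $\HH^0$-rigid.

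\begin{proposition}
\label{prop:injective}
Let $n\geq 2k+s+11$, and suppose that $G_{n-r}$ is $\HH^{k+1-r}$-rigid for $2\leq r\leq k+1$.
Then the restriction $\HH^k(G_n,V)\to\HH^k(G_{n-1},V)$ is injective.
\end{proposition}

\begin{proof}
The kernel is $E_2^{0,k}$, and $E_\infty^{0,k}=0$ by (\ref{eq:spectral}).
So it suffices to show that $E_2^{r,q}=0$ for $2\leq r\leq k+1$ and $q=k+1-r$.

As a $G_{n-p}$-module, $V$ is the direct sum of $V_p=V^{G_{n-p}}$ and its orthogonal complement.
By (\ref{eq:d1}), the $q$-th row of $E_1$ therefore contains the sequence
\begin{equation}
\label{eq:row}
\HH^q(G_{n-r+1},V_{r-1})\to\HH^q(G_{n-r},V_r)\to\HH^q(G_{n-r-1},V_{r+1}).
\end{equation}
By the rigidity hypothesis, the middle term is the whole of $E_1^{r,q}$.

For a Hilbert space $W$, let $T(W)=\HH^q(G_{n-r-1},W)$, taken with the trivial action.
Then $T$ is an additive functor with respect to bounded operators.
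Since $n-r\geq 2q+s+5$, Lemma \ref{lm:trivial} identifies (\ref{eq:row}) with
\[ T(V_{r-1})\xrightarrow{T(\delta)}T(V_r)\xrightarrow{T(\delta)}T(V_{r+1}).\]
This sequence is exact by Proposition \ref{prop:garland}.
Hence $E_2^{r,q}=0$.
\end{proof}

\begin{proposition}
\label{prop:zero}
Let $n\geq 3$ and $V^G=0$.
If $\HH=H$, assume also that $R$ is finitely generated and $n\geq 4k+s+5$.
Then the restriction $\HH^k(G_n,V)\to\HH^k(G_{n-1},V)$ is zero.
\end{proposition}

\begin{proof}
Let $N\in\{C,L\}$.
We first check that
\begin{equation}
\label{eq:parabolic}
\HH^k(N\rtimes G_{n-1},(V^N)^\perp)=0.
\end{equation}
If $\HH=H$, this is Theorem \ref{thm:affine}.
For $N=L$ we apply it to $R^{\mathrm{op}}$, using the inverse transpose and Lemma \ref{lm:stableRank}(3).
If $\HH=H_b$, we use that $H_b^*(Q,W)\cong H_b^*(Q/N,W^N)$ for an amenable normal subgroup $N$ of a discrete group $Q$ and a unitary representation $W$ (see \cite[Section 7.5]{Mon01}).

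Let $\beta\in\HH^k(G_{n-1},V)$ be the restriction of a class of $G_n$.
Then $\beta$ extends to $N\rtimes G_{n-1}$, so $(P_N)_*\beta=\beta$ by (\ref{eq:parabolic}).
Thus $\beta$ is killed by the operator $\Id-P_LP_C$, which commutes with $G_{n-1}$.

It remains to see that this operator is invertible, and we show that $\|P_LP_C\|<1$ on all of $V$.
Otherwise, for each $t>0$ there is a unit vector that every element of $C\cup L$ moves by less than $t$.
An elementary matrix outside $C\cup L$ is a commutator $e_{ij}(r)=[e_{i1}(r),e_{1j}(1)]$, so it moves this vector by less than $4t$.
This contradicts Theorem \ref{thm:knownT}(2).
\end{proof}

We are now in a position to prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main:thm}]
Put $n(k)=4k+s+7$ in case (1), and $n(k)=2k+s+11$ in case (2).
We show by induction on $k$ that $G_n$ is $\HH^k$-rigid for $n\geq n(k)$.
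This is trivial for $k=0$.
In case (1), it holds for $k=1$ by Theorem \ref{thm:knownT}(3) and the Delorme--Guichardet theorem.

In all the remaining cases, $n\geq 2k+s+11$.
Moreover, $n-r\geq n(k+1-r)$ for $r\geq 2$, so the hypothesis of Proposition \ref{prop:injective} holds by induction.
Hence the restriction $\HH^k(G_n,V)\to\HH^k(G_{n-1},V)$ is injective.
By Proposition \ref{prop:zero}, it is also zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main:coro}]
Let $R=R_0[x_1,\ldots,x_d]$, where $R_0$ is $\ZZ$ or $\GF{q}$.
By Lemma \ref{lm:stableRank}(4), we can take $s=d+2$ or $s=d+1$ respectively.
By Suslin's theorem \cite{Sus}, $\SL_n(R)=G_n$.

Let $\Gamma\leq G_n$ have finite index.
The representation of $G_n$ induced from $V$ is unitary, and its space of invariants is isomorphic to $V^\Gamma$.
So Shapiro's lemma and Theorem \ref{main:thm}(1) give
\[ H^k(\Gamma,V)\cong \Hom_\CC(H_k(G_n,\CC),V^\Gamma).\]
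By Lemma \ref{lm:trivial}, $H_k(G_n,\CC)$ agrees with the homology of the stable group $\EL(R)$.
The space $B\EL(R)^+$ is the universal cover of $B\GL(R)^+$, and $K_*(R_0)\to K_*(R)$ is an isomorphism \cite{Qui}.
Hence $H_k(G_n,\CC)\cong H_k(\SL(R_0),\CC)$.
For $R_0=\ZZ$, this is the dual of $\Lambda^k$ by Borel's theorem \cite{Bor}.
For $R_0=\GF{q}$, it vanishes when $k>0$, because $\SL(\GF{q})$ is locally finite.
\end{proof}

\section{Final remarks}

The bound on $n$ in Theorem \ref{main:thm}(1) has to grow at least linearly with $k$.
Indeed, $\SL_n(\GF{q}[x])$ is a lattice in a simple group of rank $n-1$ over a non-archimedean local field, so it has non-zero $\ell^2$-cohomology in degree $n-1$ (see \cite{PST}).
However, we do not claim that our constants are optimal.
For $R=\ZZ$, the arguments above make no use of $\SL_n(\mathbb{R})$, but they give smaller ranges than \cite{BS1} and \cite{Mon10}.

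\begin{remark}
A finitely presented group with property $[T_2]$ is stable with respect to the Frobenius norm \cite{DGLT}.
If $n\geq d+17$, the group $\SL_n(\ZZ[x_1,\ldots,x_d])$ is finitely presented by \cite{RS}, and it has property $[T_2]$ by Corollary \ref{main:coro}.
Therefore these universal lattices are Frobenius stable.
\end{remark}

We close with two questions.
In degree one, the condition $n\geq 3$ is independent of the number of variables.
Is the same true in higher degrees, and does $\SL_n(\ZZ[x_1,\ldots,x_d])$ even have property $(T_{n-2})$?
Second, the symplectic frame complex of \cite{Pit} can be defined over any commutative ring.
Does it satisfy an analogue of Theorem \ref{main:eigenvalues}, leading to higher property (T) for $\Sp_{2n}(\ZZ[x_1,\ldots,x_d])$?

\end{document}
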